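# No Dimension Reduction on Wasserstein Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the dimension of the ground space cannot be reduced in quadratic optimal transport, even by nonlinear maps that may use arbitrarily many atoms. Some finite families of measures on $\mathbb R^m$ incur distortion at least of order $(m/d)^{1/4}$ in every embedding into the Wasserstein space over $\mathbb R^d$. Representing $n$ measures with constant distortion can require $d$ of order $\log n$, which matches the Johnson–Lindenstrauss lemma for measures with polynomially many atoms. The examples come from flat tori, so no Wasserstein space over a fixed Euclidean space is universal for nonnegative curvature. The proof chains optimal couplings along a random walk and analyzes the resulting particle with Euclidean tools.

## 1. Introduction

Dimension reduction is one of the first operations applied to high-dimensional data. For points in Euclidean space its scope is known: any $n$ points can be placed in dimension $O(\log n)$ with almost no change in their distances (Johnson and Lindenstrauss, 1984). Increasingly, however, each observation is itself a distribution, such as a population of cells or a cloud of word vectors, and observations are compared in the Wasserstein distance $W_2$. The cost of working with such data depends heavily on the dimension of the space carrying the distributions. One would therefore like to replace them by distributions on a low-dimensional space with nearly the same pairwise distances.

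No volume argument stands in the way, because Wasserstein space is infinite-dimensional over any Euclidean space. Already over the real line it contains every finite subset of Hilbert space isometrically: one stores each coordinate in the position of a separate atom and keeps the atoms far apart. This raises the possibility that ground dimension can always be traded for support size.

**The problem.** Let $\nu_1,\dots,\nu_n$ be probability measures on $\mathbb R^m$ and let $D\ge1$. How large must $d$ be for there to exist probability measures $\mu_1,\dots,\mu_n$ on $\mathbb R^d$ with
$$W_2(\nu_i,\nu_j)\le W_2(\mu_i,\mu_j)\le D\,W_2(\nu_i,\nu_j)\qquad\text{for all }i,j\,?$$
In particular, do some absolute constants $d$ and $D$ work for all finite families? The $\mu_i$ may depend on the whole family in any way, and their supports are unrestricted.

**Prior work.** If each $\nu_i$ has at most $N$ atoms, applying the Johnson–Lindenstrauss lemma to the union of the supports gives $d=O(\log nN)$ with $D=2$. Izzo, Silwal and Zhou (2021) study such projections for barycenters. For general maps, negative results on dimension reduction concern other targets, such as $\ell_1$ (Brinkman and Charikar, 2005). Kloeckner (2012) showed that the Wasserstein space over a compact manifold does not embed bi-Lipschitzly into that over a compact manifold of lower dimension. His invariant measures the size of the entire space and does not constrain finite families.

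The work closest to ours is that of Andoni, Naor and Neiman (2018). They proved that the square root of *every* finite metric embeds almost isometrically into the Wasserstein space over $\mathbb R^3$. Zolotov (2019) showed that, when the ground dimension is unrestricted, Wasserstein spaces and compact flat manifolds have the same finite subsets up to arbitrarily small distortion. These results leave open whether dimension three already accounts for all such subsets. The known obstructions to embedding finite sets into these spaces, notably Markov type 2 (Ohta, 2009; Zolotov, 2018), follow from nonnegative curvature and hold in every ground dimension. To our knowledge it was not known whether $d=3$ always suffices with a constant $D$.

**Our contributions.** We prove that no fixed dimension suffices. The following bounds appear in Section 5.

- Distortion $D$ can require $d\gtrsim \log n/(D^4\log 2D)$, even when each of the $n$ measures has at most $n$ atoms. For constant $D\geq 2$, linear projection is thus optimal among all methods, up to a constant factor in $d$.
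- Passing from $\mathbb R^m$ to $\mathbb R^d$ can force distortion $\gtrsim(m/d)^{1/4}$. For our examples this order is exact when $d\ge3$.

Both follow from a new Poincaré inequality, Theorem 2, which holds over low-dimensional ground spaces and fails over high-dimensional ones.

Our proof shares a step with the method of Chewi et al. (2020) for interpolating measures. They chain optimal couplings along a sequence of measures and then treat the resulting particle as a Euclidean object. To compare a particle coupling with the optimal one, they integrate a test function built from the transport map. We use the first step in Proposition 1, with their time grid replaced by the path of a random walk on a group, and our test functions resemble theirs. Lifts of random walks to Wasserstein space were used earlier by Zolotov (2018), and our examples are quotients by codes, following Khot and Naor (2006). The new ingredient is the estimate of Appendix B, in which the spectral gap of the walk is played against the dimension of the ground space.

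**Notation.** We write $a\lesssim b$ if $a\le Kb$ for a universal constant $K$. The symbol $|\cdot|$ denotes the Euclidean norm, or the cardinality of a set. Averages $\mathbb E_x$, $\mathbb E_{x,y}$ and norms $\|\cdot\|_p$ of functions on a finite group refer to the uniform distribution, with $x$ and $y$ independent.

## 2. Background on Optimal Transport

Let $\mathcal P_2(\mathbb R^d)$ be the set of probability measures on $\mathbb R^d$ with finite second moment, with the metric
$$W_2(\mu,\nu)=\min\big\{(\mathbb E|Z-Z'|^2)^{1/2}: Z\sim\mu,\ Z'\sim\nu\big\}.$$
Finitely supported measures are dense in this space. For two such measures, an optimal coupling is supported on the subdifferential of a convex function $\varphi:\mathbb R^d\to\mathbb R$. See Villani (2003) for these facts.

We also use the Moreau envelope
$$\Phi(y)=\min_b\big\{\varphi(b)+\tfrac12|y-b|^2\big\}.$$
It is continuously differentiable, with $\nabla\Phi=\mathrm{id}-\mathrm{prox}$, where $\mathrm{prox}=(\mathrm{id}+\partial\varphi)^{-1}$. The map $2\,\mathrm{prox}-\mathrm{id}$ is 1-Lipschitz (Moreau, 1965).

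An embedding has *distortion* at most $D$ if, after rescaling, it multiplies every distance by a factor in $[1,D]$. For a finite metric space $X$, let $c_d(X)$ be the infimal distortion of its embeddings into $\mathcal P_2(\mathbb R^d)$. The next result is used only to show that our bounds are sharp.

**Theorem 1** (Andoni, Naor and Neiman, 2018, Theorem 1 with $p=2$). *Every finite metric space $(X,\rho)$ satisfies $c_3(X,\sqrt\rho)=1$.*

## 3. Random Walks in Euclidean Space and Wasserstein Space

Let $\Gamma$ be a finite abelian group and let $e_1,\dots,e_k\in\Gamma$. The continuous-time random walk and its semigroup are
$$S_t=\sum_{i=1}^k(N_i^+-N_i^-)\,e_i,\qquad P_tF(x)=\mathbb E\,F(x+S_t),$$
where the $N_i^\pm$ are independent Poisson variables of mean $t/2$. Each character $\chi$ of $\Gamma$ satisfies $P_t\chi=e^{-t\beta_\chi}\chi$, where
$$\beta_\chi=\sum_{i=1}^k\big(1-\operatorname{Re}\chi(e_i)\big).$$
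The *spectral gap* is $\beta=\min_{\chi\ne1}\beta_\chi$. We call $T\ge1$ a *mixing time* if $\sum_{\chi\neq1}e^{-T\beta_\chi}\le1/100$. By Fourier inversion, this implies
$$\big|\,|\Gamma|\,\mathbb P(S_T=y)-1\big|\le\tfrac1{100}\qquad\text{for all }y\in\Gamma.\tag{3.1}$$

For a map $f$ from $\Gamma$ to Euclidean space, Parseval's identity gives
$$\mathbb E_{x,y}|f(x)-f(y)|^2\le\frac1\beta\sum_i\mathbb E_x|f(x+e_i)-f(x)|^2.$$
We seek an analogue for a family $(\mu_x)_{x\in\Gamma}$ in $\mathcal P_2(\mathbb R^d)$, whose *energy* is
$$\mathcal E(\mu)=\sum_{i=1}^k\mathbb E_x\,W_2^2(\mu_x,\mu_{x+e_i}).$$

A first bound comes from following a particle. Suppose that the measures are finitely supported. Fix an optimal coupling $\pi_{xy}$ of each pair $(\mu_x,\mu_y)$, with $\pi_{yx}$ the transpose of $\pi_{xy}$.

> **Algorithm 1 (particle along a random walk).**
> 1. Draw $x_0$ uniformly from $\Gamma$, and draw $X_0\sim\mu_{x_0}$.
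> 2. Run the random walk $(x_t)$ from $x_0$.
> 3. When the walk jumps from $x$ to $y$, move the particle from its position $z$ to a point drawn from $\pi_{xy}(\,\cdot\mid z)$.

Applying the Markov type argument of Ball (1992) to this particle gives the following form of a result of Zolotov (2018). We include the proof in Appendix A.

**Proposition 1.** *For $x$ uniform on $\Gamma$ and every $t\ge0$,*
$$\mathbb E\,W_2^2(\mu_x,\mu_{x+S_t})\le t\,\mathcal E(\mu).$$

Together with (3.1), this yields
$$\mathbb E_{x,y}W_2^2(\mu_x,\mu_y)\lesssim T\,\mathcal E(\mu).\tag{3.2}$$
This bound does not involve $d$. The examples of Section 5 attain it when $d$ is large.

## 4. A Poincaré Inequality in Low Dimension

### 4.1 The Inequality

When the ground dimension is small compared with the spectral gap, the factor $T$ in (3.2) can be replaced by its square root.

**Theorem 2.** *Suppose that $\beta\ge8d$, and let $T$ be a mixing time. Then every family $(\mu_x)_{x\in\Gamma}$ in $\mathcal P_2(\mathbb R^d)$ satisfies*
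$$\mathbb E_{x,y}W_2^2(\mu_x,\mu_y)\lesssim\sqrt T\;\mathcal E(\mu).$$

The proof is in Appendix B. The implied constant does not depend on $d$, $k$ or $\Gamma$.

### 4.2 Motivation

Normalize $\mathcal E(\mu)=1$, and let $A$ be the mean squared distance from $\mu_x$ to the mixture $\bar\mu=\mathbb E_x\mu_x$. The distance from $\mu_x$ to $\bar\mu$ is witnessed by a test function $u_x$ with Lipschitz gradient. We follow the expected value of $u_x$ at the particle as the walk, started from $x$, mixes.

The rate of change at time $t$ is essentially a correlation between $\nabla u_x$ and a random combination of the particle's $k$ possible displacements. These have sizes $\sqrt A$ and $t^{-1/2}$ respectively. The Cauchy–Schwarz inequality therefore gives $A\lesssim\sqrt{AT}$, which is (3.2) again.

In low dimension the factor $\sqrt A$ can be removed. The gradient is nearly constant on small cubes, so only the total displacement of the mass in each cube matters. The number of cubes involved locally is exponential in $d$, and a gap of order $d$ makes all these totals average out. The argument fails for cubes that receive much more mass under $\mu_y$ than under $\bar\mu$. But such excess mass must move out of the cube as the walk proceeds, and the energy bounds how much of it there can be.

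## 5. The Case of Flat Tori

### 5.1 The Example

For $z\in\mathbb Z_q^k$, let $|z|$ be the Euclidean norm of its shortest representative in $\mathbb Z^k$. Given a subgroup $C\subseteq\mathbb Z_q^k$, equip $\Gamma=\mathbb Z_q^k/C$ with the metric
$$\rho(x,y)=\min_{c\in C}|x-y-c|.$$
Then $\Gamma$ is isometric to a subset of the flat torus $\mathbb R^k/\Lambda$, where $\Lambda=\{z\in\mathbb Z^k:z\bmod q\in C\}$.

**Theorem 3.** *Let $q\ge100$ be prime and let $k\ge q^2$. There is a subgroup $C$ for which $(\Gamma,\rho)$ has the following properties.*

1. *It embeds into $\mathcal P_2(\mathbb R^{2k})$ with distortion at most $\pi/2$, by measures that are uniform on at most $10^k$ points.*
2. *For every $1\le d\le k/q^2$, we have $c_d(\Gamma)\gtrsim\sqrt q$.*
3. *For every $d\ge3$, we have $c_d(\Gamma)\le\sqrt q$.*

### 5.2 Lower Bounds for Dimension Reduction

Two choices of the parameters answer the problem posed in the introduction.

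**Corollary 1.** *Let $n\ge2$ and $D\ge1$. There is a family of at most $n$ measures on a Euclidean space, each uniform on at most $n$ points, such that every embedding of the family into $\mathcal P_2(\mathbb R^d)$ with distortion $D$ has*
$$d\gtrsim\frac{\log n}{D^4\log 2D}.$$

**Corollary 2.** *For all $m\ge d\ge1$, there is a finite set $X\subset\mathcal P_2(\mathbb R^m)$ with $c_d(X)\gtrsim(m/d)^{1/4}$.*

Theorem 3 and its corollaries are proved in Appendix C. We add some remarks.

1. Corollary 1 has the optimal dependence on $n$. The supports contain at most $n^2$ points in total, so a linear map to dimension $O(\log n)$ preserves all their distances within a factor of 2. Such a map preserves the cost of every coupling, and hence $W_2$, to the same accuracy.
2. By Corollary 2, bounded distortion can lower the ground dimension by at most a constant factor in the worst case.
3. Flat tori have nonnegative curvature. Hence, for no $d$ does $\mathcal P_2(\mathbb R^d)$ contain all finite subsets of nonnegatively curved spaces with bounded distortion. This contrasts with Theorem 1, which places the square roots of those same metrics in $\mathcal P_2(\mathbb R^3)$.
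4. In the example, $T=q^2$ is a mixing time. Part 3 of Theorem 3 shows that the factor $\sqrt T$ in Theorem 2 cannot be improved for $d\ge3$. Part 1 shows that the hypothesis on the gap cannot be dropped.

## 6. Open Questions

We do not know whether the exponent $1/4$ in Corollary 2 is optimal over all finite families. It is not even clear whether finite subsets of $\mathcal P_2(\mathbb R^4)$ embed into $\mathcal P_2(\mathbb R^3)$ with bounded distortion. A second question is whether dimension $O(\log n)$ suffices for $n$ measures with unrestricted supports. Finally, our proof uses the quadratic cost in an essential way, and we have not treated $W_p$ for $p\ne2$.

## Appendix A. Estimates for the Random Walk

### A.1 Proof of Proposition 1

The pair $(x_t,X_t)$ of Algorithm 1 is a Markov chain on a finite set. Let $\mathcal L$ be its generator. Since $\pi_{yx}$ is the transpose of $\pi_{xy}$, the chain is reversible with respect to its initial law $\mu_x(z)/|\Gamma|$. Regard the position $X$ as a vector-valued function of the state. The spectral theorem and the inequality $1-e^{-a}\le a$ give
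$$\mathbb E|X_t-X_0|^2=2\langle X,(I-e^{t\mathcal L})X\rangle\le2t\,\langle X,-\mathcal LX\rangle.$$
Each of the $2k$ jumps $\pm e_i$ occurs at rate $1/2$, so
$$2\langle X,-\mathcal LX\rangle=\frac12\sum_{i}\sum_{\pm}\mathbb E_xW_2^2(\mu_x,\mu_{x\pm e_i})=\mathcal E(\mu).$$
Conditionally on the path of the walk, $X_0\sim\mu_{x_0}$, and $X_t\sim\mu_{x_t}$ by induction over the jumps. Thus $\mathbb E\,W_2^2(\mu_{x_0},\mu_{x_t})\le\mathbb E|X_t-X_0|^2$. This proves the claim for finitely supported measures, and the general case follows by approximation. $\square$

### A.2 Integration by Parts

For a function $F$ on $\Gamma$, put $\partial_iF(y)=F(y+e_i)-F(y)$. For a $k$-tuple $\omega=(\omega_i)$ of scalar or vector-valued functions on $\Gamma$, put
$$\operatorname{div}\omega(y)=\sum_i\big(\omega_i(y)-\omega_i(y-e_i)\big),\qquad\|\omega\|_2^2=\mathbb E_y\sum_i|\omega_i(y)|^2.$$
The generator of $P_t$ is $F\mapsto\frac12\operatorname{div}(\partial F)$.

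The first part of the next lemma is a Poisson counterpart of the semigroup formula of Ivanisvili, van Handel and Volberg (2020).

**Lemma 1.** *Let $t\ge1$ and set $\sigma_i=1-2N_i^-/t$.*

*(a) $P_t\operatorname{div}\omega(x)=\mathbb E\sum_i\sigma_i\,\omega_i(x+S_t)$.*

*(b) For vectors $a_1,\dots,a_k$ with $s^2=\sum_i|a_i|^2$,*
$$\mathbb E\Big|\sum_i\sigma_ia_i\Big|^2=\frac{2s^2}t,\qquad\mathbb E\Big|\sum_i\sigma_ia_i\Big|^4\le\frac{20s^4}{t^2}.$$

*(c) $\|P_t\operatorname{div}\omega\|_2\le t^{-1/2}e^{-t\beta/2}\,\|\omega\|_2$.*

*Proof.* (a) A Poisson variable $N$ of mean $t/2$ satisfies $\mathbb E\,G(N+1)=\mathbb E[(2N/t)\,G(N)]$. Apply this to $N_i^-$, noting that increasing $N_i^-$ by one subtracts $e_i$ from $S_t$.

(b) The $\sigma_i$ are independent and centered, with $\mathbb E\sigma_i^2=2/t$ and $\mathbb E\sigma_i^4=12/t^2+8/t^3\le20/t^2$. This gives the first identity. The fourth moment equals
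$$\sum_i\mathbb E\sigma_i^4\,|a_i|^4+\frac4{t^2}\sum_{i\ne j}\big(|a_i|^2|a_j|^2+2\langle a_i,a_j\rangle^2\big),$$
which is at most $20s^4/t^2$.

(c) The Fourier coefficient of $\operatorname{div}\omega$ at $\chi$ is $\sum_i(1-\overline{\chi(e_i)})\,\widehat\omega_i(\chi)$. It vanishes for $\chi=1$. In general its squared norm is at most $2\beta_\chi\sum_i|\widehat\omega_i(\chi)|^2$, because $\sum_i|1-\chi(e_i)|^2=2\beta_\chi$. Since $2ae^{-a}\le1$ for all $a\ge0$,
$$2\beta_\chi e^{-2t\beta_\chi}\le t^{-1}e^{-t\beta}\qquad(\chi\neq1).$$
Parseval's identity finishes the proof. $\square$

## Appendix B. Proof of the Poincaré Inequality

The proof has three steps.

1. We represent each distance $W_2(\mu_x,\bar\mu)$ by a test function with Lipschitz gradient (Lemma 2).
2. We bound the mass lying in cubes where $\mu_y$ greatly exceeds $\bar\mu$ (Lemma 3).
3. We bound the rate at which the test integrals change along the walk (Proposition 2).

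These are combined in Appendix B.5.

### B.1 Notation

Both sides of Theorem 2 are continuous in the measures, so we assume finite supports. If $\mathcal E(\mu)=0$, all the measures coincide, since $\beta>0$ means that the $e_i$ generate $\Gamma$. Otherwise we dilate $\mathbb R^d$ so that $\mathcal E(\mu)=1$. Set
$$\bar\mu=\mathbb E_x\mu_x,\qquad w_x=W_2(\mu_x,\bar\mu),\qquad A=\mathbb E_xw_x^2,\qquad B=1+\sqrt A.$$
By the triangle inequality, it suffices to prove $A\lesssim\sqrt T$.

A *cube* is a set
$$Q=\ell\,d^{-1/2}\big(a+[0,1)^d\big),\qquad a\in\mathbb Z^d,\quad\ell\in2^{\mathbb Z}.$$
Its diameter is $\ell(Q)=\ell$. Any two cubes are nested or disjoint. Put
$$Q^+=\{z:\operatorname{dist}(z,Q)\le2\ell(Q)\},\qquad\theta_Q=16\,\bar\mu(Q^+).$$
A ball of radius $r$ in $\mathbb R^d$ has volume at most $(r\sqrt{2\pi e/d})^d$. If $z\in Q^+$, then $Q$ lies in the ball of radius $3\ell(Q)$ about $z$. Since $3\sqrt{2\pi e}<13$, comparing volumes gives
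$$\big|\{Q:\ell(Q)=\ell,\ z\in Q^+\}\big|\le13^d\qquad\text{for all }z\text{ and }\ell.\tag{B.1}$$

### B.2 The Test Functions

Up to a factor, the gradient of the following function is the velocity field halfway along a Wasserstein geodesic.

**Lemma 2.** *For each $x$ there is $u_x\in C^1(\mathbb R^d)$ such that $\nabla u_x$ is 1-Lipschitz and*
$$\int u_x\,\mathrm d(\mu_x-\bar\mu)\ge\frac{w_x^2}4,\qquad\|\nabla u_x\|_{L^2(\bar\mu)}\le w_x.$$

*Proof.* Take an optimal coupling $(b,a)$ of $(\bar\mu,\mu_x)$ and a convex function $\varphi$ with $a\in\partial\varphi(b)$ almost surely. Let $\Phi$ be its Moreau envelope, and put $u_x(z)=\frac12\Phi(2z)-\frac12|z|^2$. Then
$$\nabla u_x(z)=z-\mathrm{prox}(2z)=-\tfrac12(2\,\mathrm{prox}-\mathrm{id})(2z),$$
which is 1-Lipschitz.

Since $\mathrm{prox}(a+b)=b$, the gradient at the midpoint $(a+b)/2$ equals $(a-b)/2$. The Lipschitz bound therefore gives $|\nabla u_x(b)|\le|a-b|$. A Taylor expansion about the midpoint gives
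$$u_x(a)-u_x(b)\ge\tfrac12|a-b|^2-\tfrac14|a-b|^2.$$
Both claims follow by integration. $\square$

Define $F_x(y)=\int u_x\,\mathrm d\mu_y$. The Lipschitz bound on the gradient has three consequences. For all $z,z'\in\mathbb R^d$,
$$\big|u_x(z')-u_x(z)-\langle\nabla u_x(z),z'-z\rangle\big|\le\tfrac12|z'-z|^2.\tag{B.2}$$
Integrating over an optimal coupling, for all $\nu,\nu'\in\mathcal P_2(\mathbb R^d)$,
$$\Big|\int u_x\,\mathrm d(\nu'-\nu)\Big|\le\|\nabla u_x\|_{L^2(\nu)}\,W_2(\nu,\nu')+\tfrac12W_2^2(\nu,\nu').\tag{B.3}$$
Finally, an optimal coupling of $\mu_y$ with $\bar\mu$ shows that
$$\|\nabla u_x\|_{L^2(\mu_y)}\le w_x+w_y.\tag{B.4}$$

We next form a Whitney decomposition adapted to $u_x$. The function $\gamma_x=1+|\nabla u_x|$ is 1-Lipschitz and at least 1. Let $\mathcal Q_x$ be the collection of maximal cubes $Q$ on which $\gamma_x\ge3\ell(Q)$. These cubes partition $\mathbb R^d$. The parent of $Q\in\mathcal Q_x$ has diameter $2\ell(Q)$ and contains a point where $\gamma_x<6\ell(Q)$. Hence, for $Q\in\mathcal Q_x$,
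$$3\ell(Q)\le\gamma_x\le8\ell(Q)\ \text{ on }Q,\qquad\gamma_x\ge\ell(Q)\ \text{ on }Q^+.\tag{B.5}$$

By (B.1) and (B.5), summing a geometric series over the diameters,
$$\sum_{Q\in\mathcal Q_x}\ell(Q)^2\,\mathbf 1_{Q^+}(z)\le\tfrac43\,13^d\,\gamma_x(z)^2.$$
Integrate this against $\bar\mu$ and average over $x$. Writing $p_Q$ for the fraction of $x\in\Gamma$ with $Q\in\mathcal Q_x$, we obtain from Lemma 2 that
$$\sum_Q\ell(Q)^2\,p_Q\,\theta_Q\lesssim13^dB^2.\tag{B.6}$$

### B.3 Control of the Crowded Cubes

Say that $Q$ is *crowded* at $y$ if $\mu_y(Q)>\theta_Q$. The next proof combines bump functions as in Assouad (1983) with an $L^4$ spectral gap inequality in the spirit of Matoušek (1997). An exponent larger than 2 is needed to make the sum over scales converge.

**Lemma 3.** *Summing over all cubes,*
$$\sum_Q\ell(Q)^2\,\mathbb E_y\big[\mu_y(Q)\,\mathbf 1\{\mu_y(Q)>\theta_Q\}\big]\lesssim1.$$

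*Proof.* Let $y$ be uniform and let $y'=y+S_1$. Given $(y,y')$, draw $(Z,Z')\sim\pi_{yy'}$ and put $\xi=|Z-Z'|$. Proposition 1 gives $\mathbb E\xi^2\le1$.

Fix a cube $Q$ of diameter $\ell$, and define
$$\eta_Q(z)=\min\big\{1,\ (2-\operatorname{dist}(z,Q)/\ell)_+\big\},$$
$$H(y)=\|\eta_Q\|_{L^4(\mu_y)},\qquad f_Q(y)=\mathbb P(Z\in Q,\ \xi>\ell\mid y).$$
If $Z\in Q$ and $\xi\le\ell$, then $\eta_Q(Z')=1$. Thus
$$\mu_y(Q)\le\mathbb P(Z\in Q,\ \xi>\ell\mid y,y')+H(y')^4.$$
Take fourth roots and average over $y'$. By subadditivity and concavity of the fourth root,
$$\mu_y(Q)^{1/4}\le f_Q(y)^{1/4}+P_1H(y).$$

Let $\bar H=\mathbb E_yH(y)$. Jensen's inequality gives $\bar H\le\bar\mu(Q^+)^{1/4}$. If $Q$ is crowded at $y$, then $\bar H\le\frac12\mu_y(Q)^{1/4}$. Subtracting $\bar H$ from both sides of the last display therefore shows that
$$\mu_y(Q)\,\mathbf 1\{\mu_y(Q)>\theta_Q\}\lesssim f_Q(y)+|P_1H(y)-\bar H|^4.\tag{B.7}$$

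Put $\lambda=e^{-8d}$. The operator $P_1-\mathbb E_y$ has norm at most $\lambda$ on $L^2$ and at most 2 on $L^\infty$. By the Riesz–Thorin theorem, its norm on $L^4$ is at most $\sqrt{2\lambda}\le1/2$. Applying it to $H-\bar H$ gives
$$\|P_1H-\bar H\|_4\le\sqrt{2\lambda}\,\big(\|H-P_1H\|_4+\|P_1H-\bar H\|_4\big).$$
We absorb the last term on the left, and then use the inequalities of Jensen and Minkowski:
$$\|P_1H-\bar H\|_4^4\le64\lambda^2\,\mathbb E|H(y)-H(y')|^4\le64\lambda^2\,\mathbb E|\eta_Q(Z)-\eta_Q(Z')|^4.\tag{B.8}$$

It remains to sum over $Q$. Each point lies in exactly one cube of each diameter, so
$$\sum_Q\ell(Q)^2\,\mathbb E_yf_Q(y)=\mathbb E\sum_{\ell\in2^{\mathbb Z},\ \ell<\xi}\ell^2\le\tfrac43\,\mathbb E\xi^2.$$
The function $\eta_Q$ takes values in $[0,1]$, is $\ell(Q)^{-1}$-Lipschitz, and vanishes outside $Q^+$. By (B.1),
$$\sum_Q\ell(Q)^2|\eta_Q(Z)-\eta_Q(Z')|^4\le2\cdot13^d\sum_{\ell\in2^{\mathbb Z}}\ell^2\min\{1,\xi/\ell\}^4\lesssim13^d\,\xi^2.$$
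Since $13^d\lambda^2\le1$, the lemma follows from (B.7) and (B.8). $\square$

### B.4 Control of the Derivative

Define $\Psi(t)=\mathbb E_x\,(P_tF_x)(x)$.

**Proposition 2.** *For all $t\ge1$,*
$$|\Psi'(t)|\lesssim t^{-1/2}+B^{3/2}\,t^{-3/2}.$$

*Proof.* Let $x$ be uniform and independent of the Poisson variables defining $S_t$, and set $y=x+S_t$. Given all these variables, draw $Z\sim\mu_y$. The pair $(y,Z)$ is independent of $(\sigma_i)$, although $x$ depends on them once $y$ is fixed.

*Step 1: linearization.* Let
$$v_i(y,z)=\int(z'-z)\,\pi_{y,y+e_i}(\mathrm dz'\mid z)$$
be the mean displacement of a particle at $z$ when the walk jumps by $e_i$. Put
$$s(y,z)^2=\sum_i|v_i(y,z)|^2,\qquad s=s(y,Z),\qquad V=\sum_i\sigma_i\,v_i(y,Z).$$
Jensen's inequality and Lemma 1(b) give
$$\mathbb Es^2\le1,\qquad\mathbb E\big[|V|^2\mid y,Z\big]=\frac{2s^2}t,\qquad\mathbb E\big[|V|^4\mid y,Z\big]\le\frac{20s^4}{t^2}.\tag{B.9}$$

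By Lemma 1(a), $2\Psi'(t)=\mathbb E\sum_i\sigma_i\,\partial_iF_x(y)$. By (B.2),
$$\Big|\partial_iF_x(y)-\int\langle\nabla u_x(z),v_i(y,z)\rangle\,\mu_y(\mathrm dz)\Big|\le\tfrac12W_2^2(\mu_y,\mu_{y+e_i}).$$
The right side depends only on $y$, and $\mathbb E|\sigma_i|\le\sqrt{2/t}$. Since $\mathcal E(\mu)=1$, we conclude that
$$\big|2\Psi'(t)-\mathbb E\langle\nabla u_x(Z),V\rangle\big|\le t^{-1/2}.\tag{B.10}$$

*Step 2: exceptional particles.* Let $M$ be the power of two in $(t,2t]$. Let $Q$ be the cube of $\mathcal Q_x$ containing $Z$, and write $\ell=\ell(Q)$ and $\gamma=\gamma_x(Z)$. Then
$$|\nabla u_x(Z)|\le\gamma,\qquad3\ell\le\gamma\le8\ell,\qquad\mathbb E\gamma^2\le4B^2,$$
by (B.4) and (B.5). We bound the expectation of $\gamma|V|$ on three events.

- *Fast particles: $s>\ell$.* Here $\gamma\le8s$. By (B.9), the contribution is at most $8\,\mathbb E[s|V|]\lesssim t^{-1/2}$.

- *Slow particles: $s\le\ell/M^2$.* We may assume $s>0$, since otherwise $V=0$. Then $\gamma|V|\le M^{-1}\gamma^{3/2}|V|\,s^{-1/2}$. By Hölder's inequality and (B.9), the contribution is at most
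$$M^{-1}(\mathbb E\gamma^2)^{3/4}\big(\mathbb E[\,|V|^4s^{-2}\,\mathbf 1\{s>0\}]\big)^{1/4}\lesssim B^{3/2}\,t^{-3/2}.$$

- *Crowded particles: $\mu_y(Q)>\theta_Q$.* Summing over all possible values of $Q$ and applying Lemma 3 gives $\mathbb E[\gamma^2\,\mathbf 1\{\mu_y(Q)>\theta_Q\}]\lesssim1$. By the Cauchy–Schwarz inequality and (B.9), the contribution is $\lesssim t^{-1/2}$.

Let $\mathcal G$ be the event that none of these three occurs.

*Step 3: discretization.* Divide each cube into $M^d$ subcubes whose diameter is smaller by the factor $M$. Let $R$ be the subcube of $Q$ containing $Z$, and let $z_R$ be its center. Since $\nabla u_x$ is 1-Lipschitz, replacing $\nabla u_x(Z)$ by $\nabla u_x(z_R)$ costs at most
$$M^{-1}\,\mathbb E[\ell\,|V|]\lesssim B\,t^{-3/2}.$$
We are left with
$$J=\mathbb E\big[\mathbf 1_{\mathcal G}\,\langle\nabla u_x(z_R),V\rangle\big].$$

*Step 4: cancellation.* From now on, $Q$ ranges over all cubes and $R$ over its $M^d$ subcubes. Define
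$$I_Q(y,z)=\mathbf 1\big\{\ell(Q)/M^2<s(y,z)\le\ell(Q)\big\},$$
$$\omega_i^{Q,R}(y)=\mathbf 1\{\mu_y(Q)\le\theta_Q\}\int_RI_Q(y,z)\,v_i(y,z)\,\mu_y(\mathrm dz).$$
These functions do not depend on $x$. We integrate out $Z$, condition on $x$, and apply Lemma 1(a):
$$J=\sum_Q\sum_{R}\mathbb E_x\Big[\mathbf 1\{Q\in\mathcal Q_x\}\,\big\langle\nabla u_x(z_R),\ P_t\operatorname{div}\omega^{Q,R}(x)\big\rangle\Big].$$
Only finitely many terms are nonzero.

When $Q\in\mathcal Q_x$, we have $|\nabla u_x(z_R)|\le8\ell(Q)$ by (B.5). We apply the Cauchy–Schwarz inequality in $x$, then Lemma 1(c) with $\beta\ge8d$, and then the Cauchy–Schwarz inequality in $R$. This gives
$$|J|\le8\,t^{-1/2}e^{-4dt}M^{d/2}\sum_Q\ell(Q)\,p_Q^{1/2}\Big(\sum_R\|\omega^{Q,R}\|_2^2\Big)^{1/2}.\tag{B.11}$$

Whenever $\omega^{Q,R}(y)\ne0$, we have $\mu_y(R)\le\theta_Q$. Hence
$$\sum_i|\omega_i^{Q,R}(y)|^2\le\theta_Q\int_RI_Q(y,z)\,s(y,z)^2\,\mu_y(\mathrm dz).$$
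It follows that $\sum_R\|\omega^{Q,R}\|_2^2\le\theta_Q\,\varepsilon_Q$, where
$$\varepsilon_Q=\mathbb E\big[s^2\,I_Q(y,Z)\,\mathbf 1\{Z\in Q\}\big].$$
For each value of $s$, at most $2\log_2M$ dyadic diameters satisfy $\ell/M^2<s\le\ell$. Therefore $\sum_Q\varepsilon_Q\le2\log_2M$.

A final application of the Cauchy–Schwarz inequality in (B.11), together with (B.6), yields
$$|J|\lesssim B\,t^{-1/2}\,\big(\sqrt{13M}\,e^{-4t}\big)^d\sqrt{\log_2M}.$$
For $t\ge1$ we have $\sqrt{13M}\le\sqrt{26t}\le e^{2t}$. The factor raised to the power $d$ is thus at most $e^{-2t}$, and so $|J|\lesssim B\,t^{-3/2}$.

Since $B\ge1$, combining this with (B.10) and Steps 2 and 3 proves the proposition. $\square$

### B.5 Proof of Theorem 2

Let $\Psi(\infty)=\mathbb E_x\int u_x\,\mathrm d\bar\mu$. By Lemma 2,
$$\frac A4\le\Psi(0)-\Psi(\infty).$$
We split the right side at the times $1$ and $T$.

For the initial interval, (B.3), (B.4) and Proposition 1 give
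$$|\Psi(0)-\Psi(1)|\le\mathbb E\Big[2w_x\,W_2(\mu_x,\mu_{x+S_1})+\tfrac12W_2^2(\mu_x,\mu_{x+S_1})\Big]\le2\sqrt A+\tfrac12.$$

For the middle interval, integrating Proposition 2 gives
$$|\Psi(1)-\Psi(T)|\lesssim\sqrt T+B^{3/2}.$$

For the final interval, note that $\mathbb E_yF_x(y)=\int u_x\,\mathrm d\bar\mu$. By (3.1), (B.3) and Lemma 2,
$$|\Psi(T)-\Psi(\infty)|\le\frac1{100}\,\mathbb E_{x,y}\Big|\int u_x\,\mathrm d(\mu_y-\bar\mu)\Big|\le\frac1{100}\,\mathbb E_{x,y}\Big[w_xw_y+\frac{w_y^2}2\Big]\le\frac{3A}{200}.$$

The last term can be absorbed on the left, leaving
$$A\lesssim\sqrt T+(1+\sqrt A)^{3/2}\lesssim\sqrt T+A^{3/4}.$$
Since $A$ is finite and $T\ge1$, it follows that $A\lesssim\sqrt T$. $\square$

## Appendix C. Details for the Torus Example

### C.1 Choice of the Code

Since $\sum_{j\in\mathbb Z}e^{-j^2}<1.78$, the number of $\zeta\in\mathbb Z^k$ with $|\zeta|^2\le k$ is at most
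$$e^k\sum_{\zeta\in\mathbb Z^k}e^{-|\zeta|^2}<5^k.$$

Let $r$ be the least integer with $q^r>5^k$, and let $G$ be a uniformly random $r\times k$ matrix over $\mathbb Z_q$. Each nonzero $\zeta\in\mathbb Z_q^k$ satisfies $G\zeta=0$ with probability $q^{-r}$. By the union bound, we can fix $G$ so that every nonzero vector in its kernel has $|\zeta|^2>k$. Let $C$ be the row space of $G$. Then
$$|C|\le q^r\le q\,5^k\le10^k.$$

Let $e_1,\dots,e_k$ be the images in $\Gamma=\mathbb Z_q^k/C$ of the standard basis. The characters of $\Gamma$ are
$$\chi_\zeta(x)=\exp\big(2\pi\mathrm i\langle\zeta,x\rangle/q\big),\qquad\zeta\in\ker G.$$
The inequality $1-\cos a\ge2a^2/\pi^2$ on $[-\pi,\pi]$ gives $\beta_{\chi_\zeta}\ge8|\zeta|^2/q^2$. Consequently
$$\beta\ge\frac{8k}{q^2},\qquad\sum_{\chi\ne1}e^{-q^2\beta_\chi}\le e^{-7k}\sum_{\zeta\in\mathbb Z^k}e^{-|\zeta|^2}\le\frac1{100}.\tag{C.1}$$
In particular, $T=q^2$ is a mixing time.

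We also need typical points of $\Gamma$ to be far apart. Consider the integer points of norm at most $q\sqrt k/200$. Since $q\ge100$, the unit cubes centered at these points lie in the ball of radius $q\sqrt k/100$. There are therefore at most $(q\sqrt{2\pi e}/100)^k$ such points. The fraction of $\mathbb Z_q^k$ within distance $q\sqrt k/200$ of $C$ is then at most $(\sqrt{2\pi e}/10)^k\le1/2$. Hence
$$\mathbb E_{x,y}\,\rho(x,y)^2\gtrsim q^2k.\tag{C.2}$$

### C.2 Proof of Theorem 3

*Part 1.* We represent each coset by the uniform measure on it, as in the orbit embeddings of Zolotov (2019). Define $\iota:\mathbb Z_q^k\to\mathbb C^k=\mathbb R^{2k}$ by
$$\iota(z)=\frac q{2\pi}\big(e^{2\pi\mathrm iz_j/q}\big)_{j=1}^k.$$
Comparing chords with arcs gives
$$\tfrac2\pi|z-z'|\le|\iota(z)-\iota(z')|\le|z-z'|.$$

Let $\nu_x$ be uniform on $\iota(x+C)$. Translation by a shortest element of $y-x+C$ couples $\nu_x$ with $\nu_y$ and moves every point by at most $\rho(x,y)$. Conversely, any two points of the respective supports are at distance at least $\frac2\pi\rho(x,y)$. Therefore
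$$\tfrac2\pi\,\rho(x,y)\le W_2(\nu_x,\nu_y)\le\rho(x,y).$$

*Part 2.* Let $d\le k/q^2$, and suppose that measures $\mu_x\in\mathcal P_2(\mathbb R^d)$ satisfy
$$\rho(x,y)\le W_2(\mu_x,\mu_y)\le D\,\rho(x,y).$$
Since $\rho(x,x+e_i)\le1$, we have $\mathcal E(\mu)\le kD^2$. By (C.1), Theorem 2 applies with $T=q^2$. Together with (C.2), it gives
$$q^2k\lesssim\mathbb E_{x,y}W_2^2(\mu_x,\mu_y)\lesssim q\,kD^2.$$
Thus $D\gtrsim\sqrt q$.

*Part 3.* Let $\rho_1$ be the word metric on $\Gamma$ generated by $\pm e_1,\dots,\pm e_k$. An integer vector $z$ with entries in $[-q/2,q/2]$ satisfies $|z|_1\le|z|^2\le\frac q2|z|_1$. Minimizing over representatives gives
$$\rho_1\le\rho^2\le\tfrac q2\,\rho_1.$$
Theorem 1, applied to $\rho_1$, shows that $c_d(\Gamma)\le c_3(\Gamma)\le\sqrt{q/2}$ for $d\ge3$. $\square$

### C.3 Proofs of the Corollaries

Parts 1 and 2 of Theorem 3 provide a universal constant $c_0>0$ such that the family $X=\{\nu_x:x\in\Gamma\}$ satisfies
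$$c_d(X)\ge c_0\sqrt q\qquad\text{whenever }d\le k/q^2.$$

*Proof of Corollary 1.* By Bertrand's postulate, there is a prime $q\ge100$ with $c_0\sqrt q>D$ and $q\lesssim D^2$. Put $k=\lfloor\log n/\log q\rfloor$.

If $k<q^2$, then $\log n<q^2\log q\lesssim D^4\log2D$, and the claim holds for any family because $d\ge1$. Otherwise, $X$ has at most $q^k\le n$ members, each with at most $10^k\le n$ atoms. An embedding with distortion $D$ must then have
$$d>\frac k{q^2}\gtrsim\frac{\log n}{D^4\log2D}.\qquad\square$$

*Proof of Corollary 2.* Put $k=\lfloor m/2\rfloor$. If $k/d<200^2$, then $m/d$ is bounded by a universal constant, and the claim holds because distortion is at least 1.

Otherwise, choose a prime $q$ between $\frac12\sqrt{k/d}$ and $\sqrt{k/d}$. Then $q\ge100$, $k\ge q^2$ and $d\le k/q^2$. Viewing $X$ as a subset of $\mathcal P_2(\mathbb R^m)$, we obtain $c_d(X)\ge c_0\sqrt q\gtrsim(m/d)^{1/4}$. $\square$
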